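# The Regularity Problem for Parabolic Equations in Open Sets with Parabolic Uniformly Rectifiable Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^{n+1}$ be an open set whose boundary is time-symmetric Ahlfors–David regular and parabolic uniformly rectifiable. Let $L=\partial_t-\operatorname{div}A\nabla$, where $A$ satisfies the Dahlberg–Kenig–Pipher condition with an arbitrary constant. We prove that, for each $1<p<\infty$, the following statements are equivalent.

1. The $L^p$ regularity problem for $L$ is solvable.
2. The $L^{p'}$ Dirichlet problem for $L^*$ is solvable.

For the heat equation in corkscrew open sets, the equivalence holds without any assumption of rectifiability.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Statement of the main results. 4. Construction of the extension and of distance functions. 5. Passing to the adjoint equation and packing the stopping cubes. 6. Integrating by parts in a stopping time regime. 7. The proof of Theorem 3.3. Appendix A. Barriers. Appendix B. Regular gradients on graphs.

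## 1. Introduction

In the regularity problem one prescribes boundary values with one derivative in $L^p$, and asks for an $L^p$ bound on the non-tangential maximal function of the gradient of the solution. Kenig [Ke, Problem 3.2.2] asked whether this problem is solvable for the Laplacian in chord-arc domains. Mourgoglou and Tolsa answered his question by proving the following.

**Theorem 1.1** ([MT]). *Let $\Omega$ be a bounded corkscrew domain with Ahlfors–David regular boundary, and let $1<p\le2$. For the Laplacian, the following are equivalent.*

*(a) The $L^{p'}$ Dirichlet problem is solvable.*

*(b) The $L^p$ regularity problem is solvable, with data in the Hajłasz–Sobolev space.*

Mourgoglou, Poggi and Tolsa [MPT] extended this to Dahlberg–Kenig–Pipher (DKP) operators, when the boundary is uniformly rectifiable. Dindoš, Hofmann and Pipher [DHP] independently treated Lipschitz domains. Our aim is to establish the parabolic versions of these results. For the heat equation we obtain the following, in the terminology of Section 2.

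**Theorem 1.2.** *Let $\Omega\subset\mathbb R^{n+1}$ be a corkscrew open set with time-symmetric ADR boundary, and let $1<p<\infty$. The following are equivalent.*

*(a) The $L^{p'}$ Dirichlet problem for the adjoint heat equation is solvable.*

*(b) The $L^p$ regularity problem for the heat equation is solvable.*

The main work is in Theorem 3.1, which proves (a) $\Rightarrow$ (b) for all parabolic DKP operators when the boundary is parabolic uniformly rectifiable. The converse is Theorem 3.3.

Brown [Br] solved the regularity problem for the heat equation in Lipschitz cylinders. In time-varying graph domains, Lewis and Murray [LM] solved the Dirichlet problem when the graph is *regular*, meaning that it is Lip(1,1/2) with a half time derivative in BMO. Hofmann and Lewis [HL1, HL2] solved the regularity problem when that derivative is small, and Nyström [Ny] studied duality in graph domains for constant coefficients. For DKP operators, Dindoš, Li and Pipher [DLP] solved the regularity problem in Lipschitz cylinders. In cylinders, the implication from regularity to Dirichlet solvability is due to Dindoš and Dyer [DD].

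All results on the parabolic regularity problem known to us concern cylinders or graph domains. The Dirichlet theory has gone much further [GH, NS, BHHLN2]. In particular, parabolic uniform rectifiability is now known to be necessary for $L^p$ solvability [BHMN], and to be characterized by Carleson measure estimates [BHHW].

One obstacle is the choice of data. In a half-space the normal derivative of the solution is $\pm(\partial_t-\Delta_x)^{1/2}f$, so $f$ must have half a time derivative in $L^p$. The Hajłasz space of the parabolic metric does not ensure this, and on a general boundary there are no time lines along which to differentiate. We use instead a square function of affine approximations, in the spirit of Dorronsoro [Do] and of Azzam, Mourgoglou and Villa [AMV]. On graphs it is controlled by the classical norm (Appendix B).

Our main tool is the bilateral corona decomposition of Bortz, Hoffman, Hofmann, Luna-Garcia and Nyström [BHHLN1], a parabolic form of the construction of David and Semmes [DS]. Each stopping time regime has a fixed transversal direction. In [BHHLN1] the geometric square function is transferred from the set to an approximating graph. We transfer it to a distance function adapted to the regime, and transfer the square function of the data to an extension in the same way. The estimate then follows by integrating by parts in each regime. In contrast to [MT, MPT], no regularity problem has to be solved in approximating subdomains.

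Several other ideas are borrowed. Duality with an inhomogeneous adjoint problem goes back to Kenig and Pipher [KP1], and the majorization in Lemma 2.9 follows [MPT]. The splitting into tangential and conormal parts is modelled on [KP2] and on Feneuil's argument in the elliptic half-space [Fe]. The exchange of time and transversal derivatives comes from [HL1, HL3].

We prove the estimates for continuous, compactly supported data. We assume Ahlfors–David regularity at all scales, which excludes cylinders with bounded base. The Neumann problem is not addressed.

Section 2 contains definitions, and Section 3 contains the precise statements and an outline. Theorem 3.1 is proved in Sections 4–6, and Theorem 3.3 in Section 7. Two auxiliary results are proved in the appendices.

## 2. Preliminaries

Let $n\ge2$ and $d=n+1$. For $Y=(X,t)\in\mathbb R^n\times\mathbb R$ put $\|Y\|=|X|+|t|^{1/2}$. Distances and balls $B(Y,r)$ refer to this metric. The operators $\nabla$ and $\operatorname{div}$ act in $X$. An *affine* function is one of the form $c+\xi\cdot X$; it does not depend on $t$.

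Throughout, $\Omega$ is open, $\Sigma=\partial\Omega\neq\emptyset$, $\delta(Y)=\operatorname{dist}(Y,\Sigma)$ and $\Delta(z,r)=\Sigma\cap B(z,r)$. We let $\sigma$ be $d$-dimensional parabolic Hausdorff measure on $\Sigma$. Mean values are written $\langle\psi\rangle_E$, and $M$ is the Hardy–Littlewood maximal operator. Implicit constants depend only on $n$, $p$, apertures and the constants in the hypotheses.

**Definition 2.1.** The set $\Sigma$ is *time-symmetric ADR* if, for all $z=(X_0,t_0)\in\Sigma$ and $r>0$, both $\Delta(z,r)\cap\{t>t_0\}$ and $\Delta(z,r)\cap\{t<t_0\}$ have measure comparable to $r^d$. **We always assume this.** Put
$$\beta(z,r)=\inf_P\ r^{-1}\langle\operatorname{dist}(\cdot,P)^2\rangle_{\Delta(z,r)}^{1/2},$$
where $P$ runs over hyperplanes parallel to the $t$-axis. The set $\Sigma$ is *parabolic uniformly rectifiable* if $\beta^2\,d\sigma\,dr/r$ is a Carleson measure. The set $\Omega$ is *corkscrew* if each $B(z,r)$, $z\in\Sigma$, contains a point $Y\in\Omega$ with $\delta(Y)\gtrsim r$.

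Let $L=\partial_t-\operatorname{div}A\nabla$ and $L^*=-\partial_t-\operatorname{div}A^T\nabla$. The matrix $A(Y)$ is real, bounded, measurable and uniformly elliptic, but need not be symmetric. We set it equal to the identity outside $\Omega$.

**Definition 2.2.** Let $\mathfrak o(Y)$ be the essential oscillation of $A$ on $B(Y,\delta(Y)/2)$. We say that $A$ satisfies the *DKP condition* if
$$\int_{\Omega\cap B(z,r)}\mathfrak o^2\,\frac{dY}{\delta}\lesssim r^d\qquad(z\in\Sigma,\ r>0).$$

**Definition 2.3.** A Borel function $g\ge0$ is a *regular gradient* of $f\in C_c(\Sigma)$ if, for $\sigma$-a.e. $z$, there are affine functions $a_{z,k}$, $k\in\mathbb Z$, such that
$$|\nabla a_{z,k}|\le g(z),\qquad \sum_kE_k(z)^2\le g(z)^2,\qquad E_k(z):=2^k\langle|f-a_{z,k}|\rangle_{\Delta(z,2^{-k})}.$$

The next lemma is standard (compare [GH]); a proof is in Appendix A. Here $C_0$ denotes the continuous functions vanishing at infinity.

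**Lemma 2.4.** *There are $K,c,\gamma>0$ such that the following hold for $L$ and for $L^*$.*

*(i) Each $\psi\in C_0(\Sigma)$ is the boundary value of a unique solution in $C_0(\overline\Omega)$.*

*(ii) If $\psi\ge0$ and $\psi\ge1$ on $\Delta(z,Kr)$, then this solution is at least $c$ in $\Omega\cap B(z,r)$.*

*(iii) If a solution $u\in C(\overline\Omega)$ is non-negative and vanishes on $\Delta(z,r)$, then*
$$u(Y)\lesssim(\|Y-z\|/r)^\gamma\sup_{\Omega\cap B(z,r)}u\qquad(Y\in\Omega\cap B(z,r)).$$

For $\tau>1$ let $\Gamma_\tau(z)=\{Y\in\Omega:\|Y-z\|<\tau\delta(Y)\}$, and define
$$N_\tau w(z)=\sup_{\Gamma_\tau(z)}|w|,\qquad \widetilde N_\tau w(z)=\sup_{Y\in\Gamma_\tau(z)}\langle|w|^2\rangle^{1/2}_{B(Y,\delta(Y)/4)}.$$
As usual, different apertures give comparable $L^p(\sigma)$ norms.

**Definition 2.5.** We say that $(D^*)_q$ holds if $\|N_\tau w\|_q\lesssim\|\psi\|_q$ whenever $w$ is the solution of $L^*w=0$ with data $\psi\in C_c(\Sigma)$. We say that $(R)_p$ holds if
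$$\|\widetilde N_\tau(\nabla u)\|_p\lesssim\|g\|_p$$
whenever $u$ is the solution of $Lu=0$ with data $f\in C_c(\Sigma)$ and $g$ is a regular gradient of $f$.

**Dyadic cubes.** Let $\mathbb D$ be a system of dyadic cubes on $\Sigma$ (see [BHHLN1, Section 2]). A cube $Q$ has a size $\ell(Q)=2^{-k}$ and a center $z_Q$, with $\Delta(z_Q,c_0\ell(Q))\subset Q\subset\Delta(z_Q,C\ell(Q))$. Cubes have thin boundaries: for some $\gamma_0>0$,
$$\sigma\{z\in Q:\operatorname{dist}(z,\Sigma\setminus Q)\le\varrho\,\ell(Q)\}\lesssim\varrho^{\gamma_0}\sigma(Q).$$
A family $\mathcal C\subset\mathbb D$ *packs* if $\sum_{Q\in\mathcal C,\,Q\subset R}\sigma(Q)\lesssim\sigma(R)$ for all $R\in\mathbb D$. In that case Carleson's lemma gives, for $b_Q\ge0$,
$$\sum_{Q\in\mathcal C}b_Q\,\sigma(Q)\lesssim\int_\Sigma\sup_{Q\ni z}b_Q\,d\sigma(z).\tag{2.6}$$

**Whitney boxes.** Decompose $\Omega$ into closed parabolic dyadic boxes $I$ of size $\ell(I)\approx\operatorname{dist}(I,\Sigma)$. Let $\{\varphi_I\}$ be an associated smooth partition of unity, with the usual derivative bounds. Taking the ratio $\ell(I)/\operatorname{dist}(I,\Sigma)$ small, we can fix open concentric dilates $I^*$ such that:

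- $I^*$ contains $\operatorname{supp}\varphi_I$, and every box $I'$ for which $\operatorname{supp}\varphi_{I'}$ meets $\operatorname{supp}\varphi_I$;
- $2I^*\subset B(Y,\delta(Y)/4)$ for all $Y\in I^*$.

Let $Q_I$ be a cube of size $\ell(I)$ containing a point of $\Sigma$ nearest to $I$. Put
$$\varphi_Q=\sum_{Q_I=Q}\varphi_I,\qquad U_Q=\bigcup_{Q_I=Q}I^*.$$
The sets $U_Q$, which may be empty, have bounded overlap, and $\int_{U_Q}dY/\delta\lesssim\sigma(Q)$.

Call two cubes *neighbors* if the ratio of their sizes lies in $[K_1^{-1},K_1]$ and their distance is at most $K_1$ times the smaller size. Fix $K_1\ge2$ so that $Q_I$ and $Q_{I'}$ are neighbors whenever $2I^*$ meets $2I'^*$. Then fix $\kappa$ so that $U_Q$ and all neighbors of $Q$ lie in $B(z_Q,\kappa\ell(Q)/4)$. Write
$$B_Q=B(z_Q,\kappa\ell(Q)),\qquad\Delta_Q=\Sigma\cap B_Q,\qquad\beta_Q=\beta(z_Q,\kappa\ell(Q)).$$
If $\Sigma$ is parabolic uniformly rectifiable, then $\sum_{Q\subset R}\beta_Q^2\sigma(Q)\lesssim\sigma(R)$.

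We use freely the maximum principle, Caccioppoli's inequality and Moser's local bound. We also use the Poincaré inequality for solutions: if $Lv=h$ or $L^*v=h$ in $I^*$, then
$$\int_{I^*}|v-\langle v\rangle_{I^*}|^2\lesssim\ell(I)^2\int_{I^*}|\nabla v|^2+\ell(I)^4\int_{I^*}h^2.\tag{2.7}$$

**An exhaustion.** Fix $z_0\in\Sigma$. Let $\mathbb D_\nu$ consist of the cubes of size at least $2^{-\nu}$ contained in some cube of size $2^\nu$ that meets $B(z_0,2^\nu)$. Let $O_\nu$ be the interior of $\bigcup\{I:Q_I\in\mathbb D_\nu\}$. Every compact subset of $\Omega$ lies in $O_\nu$ for large $\nu$.

The set $O_\nu$ is a cylinder on each of finitely many time slabs. We define $\mathcal G_\nu h$ by solving $Lw=h$, with zero lateral values, on successive slabs. The initial value on each slab is the previous terminal value, extended by zero and restricted. Sources of the form $h_0-\operatorname{div}h_1$ with $h_0,h_1\in L^2$ are allowed. We define $\mathcal G_\nu^*$ in the same way for $L^*$, backwards in time.

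Integration by parts on each slab shows that $\mathcal G_\nu$ and $\mathcal G^*_\nu$ are adjoint. We extend these solutions by zero. Restriction only lowers the energy, so the extensions satisfy Caccioppoli's inequality and Moser's bound across $\partial O_\nu$.

Suppose that $F\in C^\infty(\Omega)\cap C_0(\overline\Omega)$, and let $u$ be the solution with data $F|_\Sigma$. The maximum principle gives
$$\sup_{O_\nu}|u-F+\mathcal G_\nu LF|\le\sup_{\partial O_\nu}|u-F|\longrightarrow0,\tag{2.8}$$
and likewise for $L^*$.

**Lemma 2.9.** *Let $h$ be bounded and supported in $B(z,r)$, where $z\in\Sigma$. Let $w$ be the adjoint solution with data $\theta\in C_c(\Sigma)$, where $\theta\ge0$ and $\theta\ge1$ on $\Delta(z,Kr)$. Then $|\mathcal G^*_\nu h|\lesssim r^2\|h\|_\infty w$ in $O_\nu$.*

*Proof.* Put $v=\mathcal G^*_\nu h$ and $b=2r^2\|h\|_\infty$. Comparison with a function of $t$ alone gives $|v|\le b$. By Lemma 2.4(ii), the functions $(\pm v-bw/c)^+$ vanish where $h\ne0$. They also vanish on the lateral and terminal boundary of $O_\nu$. Using them as test functions shows that they are zero. $\square$

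## 3. Statement of the main results

**Theorem 3.1.** *Suppose that $\Sigma$ is time-symmetric ADR and parabolic uniformly rectifiable, and that $A$ satisfies the DKP condition. Let $1<p<\infty$, and assume $(D^*)_{p'}$. Then $(R)_p$ holds. Moreover, with $u,f,g$ as in Definition 2.5, for every $\tau$,*
$$\Big\|\sup_{Y\in\Gamma_\tau(z)}\frac{|u(Y)-f(z)|}{\delta(Y)}\Big\|_{L^p(d\sigma(z))}\lesssim\|g\|_p.\tag{3.2}$$

**Theorem 3.3.** *Suppose that $\Sigma$ is time-symmetric ADR and that $A$ is bounded and uniformly elliptic. If $(R)_p$ holds for some $1<p<\infty$, then there is $q_0<p'$ such that $(D^*)_q$ holds for all $q_0<q<\infty$.*

Bortz, Hofmann, Martell and Nyström [BHMN] proved the following: if $\Omega$ is corkscrew, $\Sigma$ is time-symmetric ADR, and the $L^q$ Dirichlet problem for the heat or adjoint heat equation is solvable for some $q<\infty$, then $\Sigma$ is parabolic uniformly rectifiable. Theorem 1.2 follows from this and Theorems 3.1 and 3.3.

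By interpolation with $L^\infty$, $(D^*)_q$ persists for larger $q$. Thus, in the setting of Theorem 3.1, $(D^*)_q$ gives $(R)_p$ for all $1<p\le q'$. For the heat equation this applies whenever adjoint caloric measure is in weak-$A_\infty$ [GH]. In particular, it applies in regular graph domains [LM], and in the parabolic chord-arc domains with parabolic uniformly rectifiable boundary of [NS, BHHLN2].

### 3.1. Outline of the proof of Theorem 3.1

We use the corona decomposition in the following form. A *regime* $\mathbf S$ is a family of cubes that has a largest element $Q(\mathbf S)$ and contains every cube lying between $Q(\mathbf S)$ and one of its members.

**Proposition 3.4** ([BHHLN1, Theorem 3.2]). *Let $\Sigma$ be parabolic uniformly rectifiable and let $\varepsilon>0$. Then $\mathbb D$ is the disjoint union of a family of bad cubes and of regimes $\mathbf S$, such that the bad cubes and the cubes $Q(\mathbf S)$ pack. For each $\mathbf S$ there is a unit vector $e_{\mathbf S}\in\mathbb R^n$ with the following property. If $Q\in\mathbf S$, and $P_Q$ is the hyperplane through $z_Q$ orthogonal to $(e_{\mathbf S},0)$, then*
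$$\sup_{\Delta_Q}\operatorname{dist}(\cdot,P_Q)+\sup_{P_Q\cap B_Q}\operatorname{dist}(\cdot,\Sigma)\le\varepsilon\,\ell(Q).\tag{3.5}$$

The cited theorem gives bilateral approximation, on any fixed dilate of $Q$, by one Lip(1,1/2) graph per regime. Both the error and the Lip(1,1/2) constant are as small as we wish. Taking $e_{\mathbf S}$ to be the direction of the graph gives (3.5). We fix $\varepsilon$ in Section 4, depending only on $n$ and the ADR constant.

In Section 4 we construct an extension $F$ of $f$, and a signed distance function $\lambda$ for each regime. In Section 5 we reduce (3.2) to a bound for $\langle LF,v\rangle$, where $v$ solves an adjoint equation. We then subdivide the regimes so that the sizes of $g$ and $v$ are controlled on each piece. Section 6 estimates the contribution of one piece.

## 4. Construction of the extension and of distance functions

Fix $f\in C_c(\Sigma)$ and a regular gradient $g\in L^p$. We may assume $g>0$. By Definition 2.3, the mean oscillation of $f$ on $\Delta(z,r)$ is $\lesssim rg(z)$. Telescoping gives, for a.e. $z$ and all $r>0$,
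$$\langle|f-f(z)|\rangle_{\Delta(z,r)}\lesssim r\,g(z).\tag{4.1}$$

For $Q\in\mathbf S$, let $\mathcal A_Q$ be the space of affine functions whose gradient is orthogonal to $e_{\mathbf S}$. For bad $Q$, let $\mathcal A_Q$ be the constants. Let $\Pi_Q$ be the orthogonal projection of $L^2(Q,\sigma)$ onto $\mathcal A_Q$.

**Lemma 4.2.** *If $\varepsilon$ is small, then*
$$\sup_{B_Q}|\Pi_Q\psi|+\ell(Q)|\nabla\Pi_Q\psi|\lesssim\langle|\psi|\rangle_Q,$$
*with a constant independent of $\varepsilon$.*

*Proof.* Write $\ell=\ell(Q)$. First let $a\in\mathcal A_Q$ be non-constant, and put $\xi=\nabla a/|\nabla a|$. The points $z_Q\pm\frac12c_0\ell(\xi,0)$ lie in $P_Q$. By (3.5), they are within $\varepsilon\ell$ of points $z_\pm\in\Sigma$. The surface balls $\Delta(z_\pm,c_0\ell/8)$ lie in $Q$, and the values of $a$ on them differ by at least $c_0\ell|\nabla a|/2$. Hence $\ell|\nabla a|\lesssim\langle|a|\rangle_Q$, and so $\sup_{B_Q}|a|\lesssim\langle|a|\rangle_Q$.

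For $a=\Pi_Q\psi$ we now have
$$\langle a^2\rangle_Q=\langle a\psi\rangle_Q\lesssim\langle a^2\rangle_Q^{1/2}\langle|\psi|\rangle_Q,$$
which proves the lemma. $\square$

For continuous $\psi$ on $\Sigma$ define
$$\mathcal E\psi=\sum_Q\varphi_Q\,\Pi_Q\psi,\qquad F=\mathcal Ef.$$
The operator $\mathcal E$ preserves constants. By Lemma 4.2, $F\in C^\infty(\Omega)\cap C_0(\overline\Omega)$ and $F|_\Sigma=f$. Applying that lemma to $f-f(z)$ and using (4.1), we get, for a.e. $z$,
$$\delta^{-1}|F-f(z)|+|\nabla F|+\delta|\partial_tF|\lesssim g(z)\quad\text{in }\Gamma_\tau(z).\tag{4.3}$$

Now fix a regime $\mathbf S$, and choose coordinates in which $e_{\mathbf S}=e_n$. Define
$$\lambda=x_n-\mathcal E(x_n),\qquad\alpha_Q(\psi)=\ell(Q)^{-1}\inf_{a\in\mathcal A_Q}\langle|\psi-a|\rangle_{\Delta_Q}.$$

**Lemma 4.4.** *Suppose that $Q$ and all its neighbors belong to $\mathbf S$, and let $\ell(Q)=2^{-k}$. If $\varepsilon$ is small, the following hold.*

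*(i) In $U_Q$,*
$$|\partial_n\mathcal E\psi|+\delta|\nabla^2\mathcal E\psi|+\delta|\partial_t\mathcal E\psi|+\delta^2|\nabla\partial_t\mathcal E\psi|\lesssim\alpha_Q(\psi).$$

*(ii) $\alpha_Q(x_n)\lesssim\beta_Q$.*

*(iii) For a fixed integer $k_0$ and a.e. $z\in Q$, $\ \alpha_Q(f)\lesssim E_{k-k_0}(z)+\beta_Q\,g(z)$.*

*(iv) In $U_Q$, $\ |\lambda|\approx\delta$ and $|\nabla\lambda-e_n|\le1/2$.*

*Proof.* (i) Let $a$ realize $\alpha_Q(\psi)$. Every $Q'$ that contributes to $\mathcal E\psi$ in $U_Q$ is a neighbor of $Q$, so $\mathcal A_{Q'}=\mathcal A_Q$. Thus, in $U_Q$,
$$\mathcal E\psi-a=\sum_{Q'}\varphi_{Q'}\Pi_{Q'}(\psi-a).$$
Differentiate and apply Lemma 4.2. The derivatives in (i) all annihilate $a$.

(ii) Let $\{\xi\cdot X=c\}$, $|\xi|=1$, be a plane realizing $\beta_Q$. If $|\xi_n|\ge1/2$, then $x_n-(\xi\cdot X-c)/\xi_n$ belongs to $\mathcal A_Q$, and (ii) follows. If $|\xi_n|<1/2$, then by (3.5) the function $\xi\cdot X-c$ differs on $\Delta_Q$ by at most $\varepsilon\ell(Q)$ from an element of $\mathcal A_Q$ of slope at least $1/2$. Lemma 4.2 then gives $\beta_Q\gtrsim1$, while $\alpha_Q(x_n)\le\varepsilon$.

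(iii) Choose $k_0$ so that $\Delta_Q\subset\Delta(z,2^{k_0-k})$. In the formula for $a_{z,k-k_0}$, replace $x_n$ by its best approximation from $\mathcal A_Q$, and use (ii).

(iv) Let $c_Q$ be the value of $x_n$ on $P_Q$. The first term in (3.5) and Lemma 4.2 give, in $U_Q$,
$$|\mathcal E(x_n)-c_Q|\lesssim\varepsilon\ell(Q),\qquad|\nabla\mathcal E(x_n)|\lesssim\varepsilon.$$
The second term in (3.5) gives $\delta\le|x_n-c_Q|+\varepsilon\ell(Q)$ there. Since $\delta\approx\ell(Q)$ and $|x_n-c_Q|\lesssim\ell(Q)$ in $U_Q$, (iv) follows for small $\varepsilon$. $\square$

## 5. Passing to the adjoint equation and packing the stopping cubes

Let $u$ be the solution with data $f$. Put
$$x_I=\ell(I)^{-1}\langle|u-F|\rangle_I,\qquad\mathcal X(z)=\sup\{x_I:I\cap\Gamma_{\tau'}(z)\ne\emptyset\},$$
where $\tau'$ is large compared with $\tau$. Moser's bound for $u-f(z)$ and (4.3) show that the supremum in (3.2) is $\lesssim\mathcal X(z)+g(z)$. Caccioppoli's inequality shows that (3.2), for all apertures, implies $(R)_p$. It therefore suffices to prove
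$$\|\mathcal X\|_p\lesssim\|g\|_p.\tag{5.1}$$

By monotone convergence we may restrict the supremum to finitely many boxes. Then $\mathcal X=\sum x_I1_{D_I}$, with disjoint sets $D_I\subset\Delta(z_{Q_I},C\ell(I))$. Choose $b\ge0$ with $\|b\|_{p'}=1$ and $\|\mathcal X\|_p=\int\mathcal Xb\,d\sigma$. Define
$$c_I=\frac1{\sigma(Q_I)}\int_{D_I}b\,d\sigma,\qquad h=\operatorname{sgn}(u-F)\sum_I\frac{c_I\,\sigma(Q_I)}{\ell(I)\,|I|}\,1_I.$$
Then $\delta^2|h|\lesssim c_I$ on $I$, and $\|\mathcal X\|_p=\int(u-F)h$. By (2.8),
$$\|\mathcal X\|_p=-\lim_{\nu\to\infty}\mathfr B(\mathcal G_\nu^*h),\qquad\mathfrak B(w):=\int\big(A\nabla F\cdot\nabla w+w\,\partial_tF\big)\,dY.\tag{5.2}$$
Fix $\nu$ and write $v=\mathcal G^*_\nu h$. All the bounds below are uniform in $\nu$.

Choose $\theta_I\in C_c(\Sigma)$ with $0\le\theta_I\le1$, equal to $1$ on $\Delta(z_{Q_I},C'\ell(I))$ and supported in the double of that ball. Here $C'$ is a large constant. Let $\Theta=\sum c_I\theta_I$. For $\psi\ge0$,
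$$\int\Theta\psi\,d\sigma\lesssim\sum_I\int_{D_I}b\,M\psi\,d\sigma\lesssim\|\psi\|_p,$$
so $\|\Theta\|_{p'}\lesssim1$.

Let $V$ be the adjoint solution with data $\Theta$. Applying Lemma 2.9 to each $h1_I$ gives $|v|\lesssim V$. By $(D^*)_{p'}$, there is a positive function $H$ with
$$H\ge N_{\tau_0}V+\Theta,\qquad\|H\|_{p'}\lesssim1,$$
where $\tau_0$ is so large that $2I^*\subset\Gamma_{\tau_0}(z)$ for all $z\in Q_I$. This is our only use of $(D^*)_{p'}$. Put
$$m_Q=\sup_{R\supseteq Q}\langle g\rangle_R,\qquad m_Q'=\sup_{R\supseteq Q}\langle H\rangle_R.$$
If $Q_I$ is a neighbor of $Q$, then $\theta_I=1$ on $Q$, so $c_I\le\inf_Q\Theta$. Hence (4.3) and Caccioppoli's inequality give
$$
\begin{gathered}
\sup_{U_Q}\big(|\nabla F|+\delta|\partial_tF|\big)\lesssim m_Q,\qquad\sup_{U_Q}\big(|v|+\delta^2|h|\big)\lesssim m'_Q,\\
\int_{U_Q}\delta|\nabla v|^2\lesssim(m'_Q)^2\sigma(Q).
\end{gathered}\tag{5.3}
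$$
For the same reason, for every $R\in\mathbb D$,
$$\sum_{Q\subset R}\int_{U_Q}\delta|h|\lesssim\int_R\Theta\,d\sigma\le m_R'\,\sigma(R).\tag{5.4}$$

We now refine the corona decomposition. Call a cube a *top* if it is of one of the following types:

- a bad cube, or one of the cubes $Q(\mathbf S)$;
- a cube of size $2^\nu$ or $2^{-\nu-1}$;
- a cube $Q$ for which $\lfloor\log_2m_Q\rfloor$ or $\lfloor\log_2m'_Q\rfloor$ exceeds the corresponding value for its parent.

The *tree* with top $R$ consists of the cubes for which $R$ is the smallest top containing them. Each tree is a single bad cube or is contained in one regime. On a tree with top $R$ we have $m_Q\approx m_R$ and $m'_Q\approx m'_R$. Also, $\mathbb D_\nu$ is a union of trees. An *edge cube* is a cube that has a neighbor in another tree. In particular, bad cubes are edge cubes.

**Lemma 5.5.** *The tops pack, and so do the edge cubes.*

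*Proof.* The first two types of tops pack. Fix $R$, and consider the cubes $Q\subsetneq R$ at which $\lfloor\log_2m_Q\rfloor$ increases to a given value $j$. They are disjoint and satisfy $\langle g\rangle_Q\ge2^j$. They occur only if $2^j>\langle g\rangle_R$. Summing over $j$, their total measure is at most
$$\sum_{2^j>\langle g\rangle_R}2^{-j}\int_Rg\,d\sigma\le2\sigma(R).$$
The same argument applies to $m'_Q$.

For a cube $R$, let $\mathcal B(R)$ consist of the cubes $P\subset R$ with $\ell(P)\ge\ell(R)/K_1$ or $\operatorname{dist}(P,\Sigma\setminus R)\le K_1\ell(P)$. The thin boundary property gives $\sum_{P\in\mathcal B(R)}\sigma(P)\lesssim\sigma(R)$. If $P\subset R_0\subset R$ and $P\in\mathcal B(R)$, then $P\in\mathcal B(R_0)$. Hence the union of the families $\mathcal B(R)$, over all tops $R$, packs.

Let $Q,Q'$ be neighbors in different trees, with tops $R,R'$ and $\ell(R')\le\ell(R)$. If $\ell(Q')<\ell(R')/K_1$, then $\ell(Q)<\ell(R')$. In that case $Q$ is disjoint from $R'$, since otherwise $R=R'$. So in every case $Q'\in\mathcal B(R')$. Each edge cube is thus a member, or a neighbor of a member, of a packing family. Adding neighbors preserves packing. $\square$

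For a tree $T$, let $T^\circ$ be the set of its cubes that are not edge cubes, and put $\eta_T=\sum_{Q\in T^\circ}\varphi_Q$. The next estimate is proved in Section 6.

**Proposition 5.6.** *If $T\subset\mathbb D_\nu$ is a tree with top $R$, then $|\mathfrak B(\eta_Tv)|\lesssim m_Rm_R'\,\sigma(R)$.*

*Proof of Theorem 3.1, assuming Proposition 5.6.* If $\varphi_Qv\not\equiv0$, then $Q$ belongs to $\mathbb D_\nu$ or is an edge cube. Therefore
$$\mathfrak B(v)=\sum_{T\subset\mathbb D_\nu}\mathfrak B(\eta_Tv)+\sum_{Q\text{ edge}}\mathfrak B(\varphi_Qv).$$
By (5.3), $|\mathfrak B(\varphi_Qv)|\lesssim m_Qm'_Q\sigma(Q)$. Proposition 5.6, Lemma 5.5 and (2.6) now give
$$|\mathfrak B(v)|\lesssim\sum_{Q\text{ top or edge}}m_Qm'_Q\,\sigma(Q)\lesssim\int_\Sigma Mg\,MH\,d\sigma\lesssim\|g\|_p.$$
With (5.2), this proves (5.1). $\square$

## 6. Integrating by parts in a stopping time regime

We prove Proposition 5.6. We may assume $T^\circ\neq\emptyset$, so that $T$ lies in a regime $\mathbf S$. We use the coordinates and the function $\lambda$ associated with $\mathbf S$. By homogeneity we may take $m_R=m'_R=1$. Write
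$$\eta=\eta_T,\qquad U=\bigcup_{Q\in T^\circ}U_Q,\qquad U'=\bigcup_{Q\in T\setminus T^\circ}U_Q.$$
Then $\operatorname{supp}\eta$ is a compact subset of $U\subset O_\nu$, and $\eta=1$ on $U\setminus U'$. By (5.3), (5.4) and Lemma 5.5,
$$|\nabla F|+|v|+\delta^2|h|\lesssim1\ \text{ in }U,\qquad\int_U\delta|h|+\int_{U'}\delta|\nabla v|^2\lesssim\sigma(R).\tag{6.1}$$

### 6.1. Auxiliary lemmas

We collect all the small quantities in one function:
$$\mathfrak a=1_{U'}+\mathfrak o+\sum_{Q\in T^\circ}\big(\alpha_Q(f)+\beta_Q\big)1_{U_Q}.$$

**Lemma 6.2.** *We have $\mathfrak a\lesssim1$ and $\int_U\mathfrak a^2\,dY/\delta\lesssim\sigma(R)$.*

*Proof.* Lemma 5.5, the DKP condition and uniform rectifiability control the terms $1_{U'}$, $\mathfrak o$ and $\beta_Q$. For $Q\in T$ we have $\langle g\rangle_Q\le2$, so $g\le4$ on at least half of $Q$. Lemma 4.4(iii) then gives $\alpha_Q(f)\lesssim1$, and also
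$$
\begin{aligned}
\sum_{Q\in T^\circ}\alpha_Q(f)^2\sigma(Q)&\le2\int_{R\cap\{g\le4\}}\sum_{z\in Q\in T^\circ}\alpha_Q(f)^2\,d\sigma(z)\\
&\lesssim\int_R\Big(1+\sum_{z\in Q\subset R}\beta_Q^2\Big)d\sigma(z)\lesssim\sigma(R).\qquad\square
\end{aligned}
$$

Let $\widetilde A=\sum_I\varphi_I\langle A\rangle_I$. This matrix is smooth and uniformly elliptic, and
$$|A-\widetilde A|+\delta|\nabla\widetilde A|+\delta^2|\partial_t\widetilde A|\lesssim\mathfrak o.$$
Together with Lemma 4.4, this gives, in $U$,
$$
\begin{gathered}
|A-\widetilde A|+|\partial_nF|+|\partial_n\lambda-1|+\delta|\partial_tF|+\delta|\partial_t\lambda|\lesssim\mathfrak a,\\
\delta|\nabla\eta|+\delta^2|\partial_t\eta|\lesssim1_{U'}\le\mathfrak a^2.
\end{gathered}\tag{6.3}
$$

Call a smooth function $\zeta$ on $U$ *slow* if
$$|\zeta|\lesssim1,\qquad\delta|\nabla\zeta|+\delta^2|\partial_t\zeta|\lesssim\mathfrak a.$$
The functions $\eta$ and $\operatorname{sgn}\lambda$ are slow, as are the entries of $\widetilde A$, $\nabla F$ and $\nabla\lambda$. Sums and products of slow functions are slow. By Lemma 4.4(iv), so are $1/\partial_n\lambda$ and $1/a_0$, where
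$$a_0:=\widetilde A\nabla\lambda\cdot\nabla\lambda\approx1.$$
Call a function *admissible* if it is $\eta$ times a slow function.

Since $v$ need not be differentiable in time, we introduce $\tilde v=\sum_I\varphi_I\langle v\rangle_I$. Put
$$\mathfrak b=\delta|\nabla v|+|v-\tilde v|+\delta|\nabla\tilde v|+\delta^2|\partial_t\tilde v|,$$
and
$$\mathscr S=\int_{\operatorname{supp}\eta}\mathfrak b^2\,\frac{dY}\delta,\qquad\mathscr R=\int_{\operatorname{supp}\eta}(\mathfrak a^2+\mathfrak a\mathfrak b)\,\frac{dY}\delta.$$
Both are finite. By (2.7) and (6.1), $\mathscr S\lesssim\int_U\delta|\nabla v|^2+\sigma(R)$. Using (6.1) again and Lemma 6.2, we obtain
$$\mathscr S\lesssim\int\eta\,\delta|\nabla v|^2+\sigma(R),\qquad\mathscr R\lesssim\sigma(R)+\sigma(R)^{1/2}\mathscr S^{1/2}.\tag{6.4}$$

For $i\in\{1,\dots,n-1,t\}$ let $J_i(P,Z)=\partial_iP\,\partial_nZ-\partial_nP\,\partial_iZ$. If $\zeta$ has compact support in $U$, integration by parts gives
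$$\int\zeta\,J_i(P,Z)=\int Z\,J_i(\zeta,P).\tag{6.5}$$
When $i\ne t$ and $\zeta,Z$ are smooth, this holds by approximation as soon as $P,\nabla P\in L^2_{\rm loc}$.

**Lemma 6.6.** *Let $w$ be $v$ or $v^2$. Let $\zeta$ and the components of the vector field $W$ be admissible.*

*(i) If $W\cdot\nabla\lambda=0$, then $\int W\cdot\nabla w=O(\mathscr R)$.*

*(ii) $\int\big(\nabla w\cdot A\nabla(\zeta\lambda)+w\,\partial_t(\zeta\lambda)\big)=\int\zeta\,\nabla w\cdot\widetilde A\nabla\lambda+O(\mathscr R)$.*

*(iii) $\int\eta\,v\,\partial_tF=O(\mathscr R)$.*

*Proof.* Let $\tilde w$ be $\tilde v$ or $\tilde v^2$, respectively. Since $v$ and $\tilde v$ are bounded, on $\operatorname{supp}\eta$ we have
$$\delta|\nabla w|+|w-\tilde w|+\delta|\nabla\tilde w|+\delta^2|\partial_t\tilde w|\lesssim\mathfrak b.$$

(i) The hypothesis gives $W\cdot\nabla w=\sum_{j<n}(W_j/\partial_n\lambda)\,J_j(w,\lambda)$. By (6.5), the integral equals
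$$\sum_{j<n}\int\lambda\,J_j(W_j/\partial_n\lambda,\,w).$$
Each integrand is $O(\mathfrak a\mathfrak b/\delta)$.

(ii) We have $\nabla w\cdot A\nabla(\zeta\lambda)=\zeta\nabla w\cdot\widetilde A\nabla\lambda+O(\mathfrak a\mathfrak b/\delta)$. Since $|\partial_t(\zeta\lambda)|\lesssim\mathfrak a/\delta$,
$$\int w\,\partial_t(\zeta\lambda)=-\int\zeta\lambda\,\partial_t\tilde w+O(\mathscr R).$$
By (6.3), $\lambda\,\partial_t\tilde w=J_t(\tilde w,\lambda^2/2)+O(\mathfrak a\mathfrak b/\delta)$. Finally, (6.5) gives
$$\int\zeta\,J_t(\tilde w,\lambda^2/2)=\frac12\int\lambda^2J_t(\zeta,\tilde w)=O(\mathscr R),$$
because $|J_t(\zeta,\tilde w)|\lesssim\mathfrak a\mathfrak b/\delta^3$.

(iii) Replacing $v$ by $\tilde v$ costs $O(\mathscr R)$. By (6.3), $\partial_tF=J_t(F,\lambda)+O(\mathfrak a^2/\delta)$. By (6.5),
$$\int\eta\tilde v\,J_t(F,\lambda)=\int\lambda\big(\partial_t(\eta\tilde v)\,\partial_nF-\partial_n(\eta\tilde v)\,\partial_tF\big).$$
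The last integrand is $O((\mathfrak a+\mathfrak b)\mathfrak a/\delta)$. Here it is essential that $\partial_nF=O(\mathfrak a)$, which is why the extension was adapted to the regimes. $\square$

**Lemma 6.7.** *We have $\mathscr S+\mathscr R\lesssim\sigma(R)$.*

*Proof.* Let $s=\operatorname{sgn}\lambda$, $\zeta=s\eta/a_0$ and $\chi=\zeta\lambda$. Then $\chi\approx\eta\delta$. The energy identity for $L^*v=h$ reads
$$2\int\chi\,A\nabla v\cdot\nabla v+\int\big(\nabla(v^2)\cdot A\nabla\chi+v^2\,\partial_t\chi\big)=2\int hv\chi.$$
By (6.1), the right side is $O(\sigma(R))$. By Lemma 6.6(ii), the second integral on the left equals $\int\zeta\,\nabla(v^2)\cdot\widetilde A\nabla\lambda+O(\mathscr R)$. Write
$$\zeta\widetilde A\nabla\lambda=\frac{s\eta}{\partial_n\lambda}\,e_n+W.$$
Then $W$ is admissible and $W\cdot\nabla\lambda=0$, so $W$ contributes $O(\mathscr R)$. Since $s$ is locally constant, (6.3) gives
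$$\int\frac{s\eta}{\partial_n\lambda}\,\partial_n(v^2)=-\int s\,v^2\,\partial_n\eta+O(\mathscr R)=O(\mathscr R).$$
Thus $\int\eta\delta|\nabla v|^2\lesssim\sigma(R)+\mathscr R$. By (6.4),
$$\mathscr S\lesssim\sigma(R)+\sigma(R)^{1/2}\mathscr S^{1/2}.$$
Since $\mathscr S$ is finite, the lemma follows. $\square$

### 6.2. Proof of Proposition 5.6

By (6.3) and Lemma 6.6(iii),
$$\mathfrak B(\eta v)=\int\eta\,\widetilde A\nabla F\cdot\nabla v+O(\mathscr R).$$
Put $\zeta=\eta\,(\widetilde A\nabla F\cdot\nabla\lambda)/a_0$, and write
$$\eta\widetilde A\nabla F=\zeta\widetilde A\nabla\lambda+W.$$
Then $\zeta$ and $W$ are admissible, and $W\cdot\nabla\lambda=0$. By parts (i) and (ii) of Lemma 6.6,
$$\mathfrak B(\eta v)=\int\big(\nabla v\cdot A\nabla(\zeta\lambda)+v\,\partial_t(\zeta\lambda)\big)+O(\mathscr R).$$
Since $L^*v=h$, the last integral equals $\int h\,\zeta\lambda$, which is $O(\sigma(R))$ by (6.1). Lemma 6.7 completes the proof of Proposition 5.6, and hence of Theorem 3.1. $\square$

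## 7. The proof of Theorem 3.3

We follow the scheme of [KP1, MT]. Let $\omega^Y$ be the adjoint parabolic measure, defined by Lemma 2.4(i) and the Riesz representation theorem. We first show that there is $K_3$ such that, if $z\in\Sigma$ and $Y_0\in\Omega\setminus B(z,2K_3r)$, then $\omega=\omega^{Y_0}$ has a density $k$ on $\Delta(z,r)$, and
$$\langle k^p\rangle^{1/p}_{\Delta(z,r)}\lesssim r^{-d}\,\omega(\Delta(z,K_3r)).\tag{7.1}$$

*Step 1: a comparison solution.* Let $\rho=K_2r$, with $K_2$ large. Choose standard smooth cutoffs $0\le\Phi_2\le\Phi_1\le1$ such that

- $\Phi_1=1$ on $B(z,K\rho)$, and $\Phi_1$ is supported in $B(z,2K\rho)$;
- $\Phi_2=1$ on $B(z,100r)$, and $\Phi_2$ is supported in $B(z,200r)$.

Let $u$ be the solution of $Lu=0$ with data $f=(\Phi_1-\Phi_2)|_\Sigma$. Then $0\le u\le1$.

In Definition 2.3 use spatial Taylor polynomials at scales below $r$, and the zero function at larger scales. This shows that $Cr^{-1}(1+\|\cdot-z\|/r)^{-d-1}$ is a regular gradient of $f$. So $(R)_p$ gives
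$$\|\widetilde N_\tau(\nabla u)\|_p\lesssim r^{d/p-1}.\tag{7.2}$$

The solution with data $\Phi_1$ is at least $c$ in $\Omega\cap B(z,\rho)$. The solution with data $\Phi_2$ is at most $Cr^n$ times the fundamental solution with pole $z-(0,(400r)^2)$. It is therefore $O(K_2^{-n})$ outside $B(z,\rho/2)$. Fix $K_2$ so that $u\ge c/2$ in $\Omega\cap B(z,\rho)\setminus B(z,\rho/2)$.

*Step 2: linear decay.* For $y\in\Delta(z,2r)$ put $S(s)=\sup_{\Omega\cap B(y,s)}u$. We claim that, for a suitable $\tau$,
$$S(s)\lesssim s\big(\widetilde N_\tau(\nabla u)(y)+r^{-1}\big),\qquad 0<s\le10r.\tag{7.3}$$
Let $\vartheta>0$ be small. At points of $\Omega\cap B(y,s)$ where $\delta\le\vartheta s$, Lemma 2.4(iii) gives $u\le C\vartheta^\gamma S(3s)$.

From any other point of $\Omega\cap B(y,s)$, follow the segment towards $y$ until $\delta=\vartheta s$. This path is covered by $C_\vartheta$ Whitney boxes, all meeting $\Gamma_\tau(y)$ with $\tau=2/\vartheta$. By (2.7) and Moser's bound, $u$ oscillates by $O(s\widetilde N_\tau(\nabla u)(y))$ on each of them. Taking $C\vartheta^\gamma\le1/6$, we obtain
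$$\frac{S(s)}s\le C\,\widetilde N_\tau(\nabla u)(y)+\frac12\,\frac{S(3s)}{3s}.$$
Iterating this, and using $u\le1$, gives (7.3).

*Step 3: the density.* Let $h_0\ge0$ be bounded, with integral $1$ and support in a small neighborhood of $Y_0$. Put $G=\mathcal G_\nu h_0$. Let $w_0$ be the adjoint solution whose data is a cutoff equal to $1$ on $\Delta(z,2K\rho)$ and supported in $\Delta(z,K_3r)$, where $K_3=4KK_2$. Moser's bound, duality and Lemma 2.9 give
$$\sup_{B(z,\rho)}G\lesssim r^{-n-2}\int h_0\,\mathcal G^*_\nu1_{B(z,2\rho)}\lesssim r^{-n}\int h_0w_0=:m.$$
By Step 1 and the maximum principle, $G\lesssim mu$ in $\Omega\cap B(z,\rho)$.

Let $y\in\Delta(z,2r)$ and $s\le2r$. Let $\Phi$ be a standard cutoff equal to $1$ on $B(y,s)$ and supported in $B(y,2s)$, and let $w$ be the adjoint solution with data $\Phi$. The adjoint form of (2.8), Caccioppoli's inequality and (7.3) give
$$
\begin{aligned}
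\int h_0w&=-\lim_{\nu\to\infty}\int\big(A\nabla G\cdot\nabla\Phi-G\,\partial_t\Phi\big)\\
&\lesssim s^n\,m\,S(4s)\lesssim s^d\,m\big(\widetilde N_\tau(\nabla u)(y)+r^{-1}\big).
\end{aligned}
$$
Letting $h_0$ concentrate at $Y_0$, we find
$$\omega(\Delta(y,s))\lesssim s^d\,r^{-n}\,\omega(\Delta(z,K_3r))\,\big(\widetilde N_\tau(\nabla u)(y)+r^{-1}\big).$$
For $y'\in\Delta(z,r)$ and $s\le r$, we have $\Delta(y',s)\subset\Delta(y,2s)$ for all $y\in\Delta(y',s)$. Averaging over such $y$ shows that $\omega\ll\sigma$ on $\Delta(z,r)$, with
$$k\lesssim r^{-n}\,\omega(\Delta(z,K_3r))\big(\widetilde N_\tau(\nabla u)+r^{-1}\big).$$
Now (7.2) gives (7.1).

*Step 4: conclusion.* By Gehring's lemma in doubling metric spaces [ZG], the weak reverse Hölder inequality (7.1) holds with some exponent $p_1>p$ and a larger $K_3$.

Let $Y\in\Gamma_\tau(z)$, and put $r_j=2^j\tau\delta(Y)$. Cover $\Delta(z,r_2)$ by boundedly many surface balls of radius comparable to $\delta(Y)$, whose $2K_3$-dilates avoid $Y$. For $j\ge1$, cover $\Delta(z,r_{j+2})\setminus\Delta(z,r_{j+1})$ by boundedly many surface balls of radius comparable to $r_j$, whose $2K_3$-dilates avoid $B(z,r_j)$.

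By Lemma 2.4(iii), $\omega^Y(\Sigma\setminus\Delta(z,r_j))\lesssim2^{-j\gamma}$. With $q_0=p_1'<p'$, Hölder's inequality on each ball gives
$$\int_\Sigma|\psi|\,d\omega^Y\lesssim\sum_{j\ge0}2^{-j\gamma}\,M(|\psi|^{q_0})(z)^{1/q_0}.$$
The maximal theorem now gives $(D^*)_q$ for all $q>q_0$. $\square$

## Appendix A. Barriers

We prove Lemma 2.4 for $L$; the adjoint case follows by reversing time. Let $\mathsf K(Y;y)$ be the fundamental solution of $L$. It satisfies two-sided Gaussian bounds [Ar], and in particular $\mathsf K(Y;y)\lesssim\|Y-y\|^{-n}$.

Let $z=(X_0,t_0)\in\Sigma$ and $\rho=2r/\vartheta$. The set $\Delta(z,\rho)\cap\{|t-t_0|\le4r^2\}$ is covered by $C\vartheta^{-n}$ balls of radius $r$, so its measure is $O(\vartheta\rho^d)$. For a small fixed $\vartheta$, the set
$$D=\Delta(z,\rho)\cap\{t<t_0-4r^2\}$$
therefore has measure comparable to $r^d$. The potential $r^{-1}\int_D\mathsf K(\cdot\,;y)\,d\sigma(y)$ is bounded and continuous, and is a solution in $\Omega$. It is $\gtrsim1$ on $B(z,r)$, and $O((r/\|Y-z\|)^n)$ far from $z$. Subtracting a constant and normalizing, we obtain a solution $P$ in $\Omega$ with
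$$P\le1,\qquad P\ge c\ \text{ on }B(z,r),\qquad P\le0\ \text{ outside }B(z,Kr/2).$$

Comparison with $P$ proves (ii). It also shows that a non-negative solution vanishing on $\Delta(z,Kr)$ satisfies
$$\sup_{\Omega\cap B(z,r)}u\le(1-c)\sup_{\Omega\cap B(z,Kr)}u.$$
Iterating gives (iii).

For (i), uniqueness follows from the maximum principle. By uniform approximation, it suffices to construct the solution for $\psi=\Phi|_\Sigma$ with $\Phi\in C_c^\infty(\mathbb R^{n+1})$. Put $u_\nu=\Phi-\mathcal G_\nu L\Phi$. These functions are uniformly bounded. They decay uniformly at infinity, by comparison with a multiple of $\mathsf K$ whose pole precedes $\operatorname{supp}\Phi$.

If $\Phi\le b$ on $B(z,Kr)$, comparison with $P$ in $O_\nu$ gives
$$\sup_{B(z,r)}(u_\nu-b)^+\le(1-c)\sup_{B(z,Kr)}(u_\nu-b)^+,$$
and similarly for $-u_\nu$. Thus the $u_\nu$ attain their boundary values uniformly in $\nu$. By interior Hölder continuity, a subsequence converges locally uniformly to the required solution. $\square$

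## Appendix B. Regular gradients on graphs

The following form of Dorronsoro's estimate shows that, in graph domains, Theorem 3.1 contains the estimate for classical data.

**Proposition B.1.** *Let $\Sigma$ be the graph of a Lip(1,1/2) function $\phi$ on $\mathbb R^{n-1}\times\mathbb R$. Let $f\in C_c(\Sigma)$, put $\hat f(x,t)=f(x,\phi(x,t),t)$, and let $1<p<\infty$. Then $f$ has a regular gradient $g$ with*
$$\|g\|_p\lesssim\|\nabla_x\hat f\|_p+\|D_t^{1/2}\hat f\|_p.$$

*Proof.* Identify $\Sigma$ with $\mathbb R^{n-1}\times\mathbb R$. Distances and measures change by bounded factors. Let $\hat f=\sum_jf_j$ be a parabolic Littlewood–Paley decomposition, with $f_j$ at frequency $2^j$. Littlewood–Paley theory and the Marcinkiewicz multiplier theorem give
$$\Big\|\Big(\sum_j4^j|f_j|^2\Big)^{1/2}\Big\|_p\lesssim\|\nabla_x\hat f\|_p+\|D_t^{1/2}\hat f\|_p.$$

Let $a_{z,k}$ be the first-order spatial Taylor polynomial of $\sum_{j\le k}f_j$ at $z$. Then $|\nabla a_{z,k}|\lesssim M(\nabla_x\hat f)(z)$. For $j\le k$, the function $f_j$ differs from its own such polynomial by $O(4^{j-k}Mf_j(z))$ on $B(z,2^{-k})$. For $j>k$, the mean of $|f_j|$ on that ball is $O(Mf_j(z))$. Hence
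$$E_k(z)\lesssim\sum_j2^{-|j-k|}\,2^jMf_j(z).$$
Therefore
$$g=C\,M(\nabla_x\hat f)+C\Big(\sum_j4^j(Mf_j)^2\Big)^{1/2}$$
is a regular gradient of $f$. The Fefferman–Stein inequality gives the stated bound. $\square$
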